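# The Assouad spectrum determines spherical maximal bounds, but not local smoothing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E\subset[1,2]$ be arbitrary and $d\ge2$. We determine, up to its boundary, the set of exponents for which the spherical maximal operator with radii in $E$ maps $L^p(\mathbb R^d)$ to $L^q(\mathbb R^d)$. The answer is an explicit formula in the Assouad spectrum of $E$, and it solves a problem of Roos and Seeger. We also disprove the companion fractal local smoothing conjecture of Beltran, Roos, Rutar and Seeger, in every dimension and for every $2<p<2d/(d-1)$. No other formula in the Assouad spectrum can replace its $L^p\to L^q$ form: in the plane, two sets of times with the same spectrum can have different sharp smoothing exponents.

## 1. Introduction

Rutar [Ru] determined which functions are Assouad spectra. Among the main applications of the spectrum are two problems in harmonic analysis whose sharp answers it was conjectured to determine. We decide both conjectures.

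### Notation

Throughout, $d\ge2$, and $E\subset[1,2]$ is nonempty. Let $N(E,\delta)$ be the least number of intervals of length $\delta$ covering $E$. The Assouad spectrum $\dim_\theta E$ of Fraser and Yu [FY] is defined for $0\le\theta<1$ by

$$b_E(\theta):=(1-\theta)\dim_\theta E=\limsup_{\delta\to0}\ \sup_{|I|=\delta^\theta}\frac{\log N(E\cap I,\delta)}{\log(1/\delta)} .$$

Put $b_E(1)=0$, and let $\beta=\dim_0E$ be the upper Minkowski dimension. The function $b_E$ is continuous and nonincreasing, and $\beta\le\dim_\theta E\le1$. The *Legendre–Assouad function* is

$$\nu_E(\alpha)=\limsup_{\delta\to0}\frac{\log\sup_{\delta\le|I|\le1}|I|^{-\alpha}N(E\cap I,\delta)}{\log(1/\delta)}=\max_{0\le\theta\le1}\big(\alpha\theta+b_E(\theta)\big).\tag{1.1}$$

The second equality is [BRRS, Theorem 1.2].

For $1\le p\le q<\infty$ we use the coordinates

$$\alpha=\frac{(d-1)q}{2}\Big(1-\frac1p-\frac1q\Big),\qquad w=\frac qp-1,\qquad\text{so that}\quad q=2+w+\frac{2\alpha}{d-1}.$$

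The map $(\alpha,w)\mapsto(1/p,1/q)$ is projective, so it sends segments to segments. The lines $\alpha=\text{const}$ pass through $(1/p,1/q)=(1,0)$.

### Spherical maximal functions

Let $\mathcal A_tf(x)$ be the mean of $f$ over the sphere of radius $t$ centred at $x\in\mathbb R^d$. Let $M_Ef=\sup_{t\in E}|\mathcal A_tf|$, initially for continuous $f$. The *type set* $\mathcal T_E$ consists of the points $(1/p,1/q)\in[0,1]^2$ for which $M_E:L^p\to L^q$ is bounded.

The following was known.

- Schlag [Sc] and Schlag–Sogge [SS] found $\overline{\mathcal T_E}$ for $E=[1,2]$.
- Seeger, Wainger and Wright [SWW] found the critical exponent on the diagonal $p=q$ for all $E$.
- Anderson, Hughes, Roos and Seeger [AHRS] and Roos and Seeger [RS1] placed $\overline{\mathcal T_E}$ between two quadrilaterals determined by the Minkowski and quasi-Assouad dimensions. The paper [RS1] determines $\overline{\mathcal T_E}$ for finite unions of quasi-Assouad regular sets, and shows that every closed convex set between the quadrilaterals occurs.
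- The problem for radial functions was solved in [BRS].

For general $E$, Roos and Seeger [RS2, §5] conjectured a description in terms of $\nu_E$. Our first theorem solves this problem.

**Theorem A.** *For every $d\ge2$ and every $E$, the closure of $\mathcal T_E$ is the set of $(1/p,1/q)$ with $1\le p\le q\le\infty$ such that*

$$\frac dp-\frac{1-\beta}q\le d-1\tag{1.2}$$

*and*

$$(1-\theta)\Big[\frac{\dim_\theta E}{q}-\frac{d-1}2\Big(1-\frac1p-\frac1q\Big)\Big]\le\frac dq-\frac1p\qquad\text{for all }0\le\theta<1.\tag{1.3}$$

Necessity comes from known examples [AHRS, RS1]. For $d\ge3$, sufficiency turns out to follow by interpolation from an $L^2$ estimate in [BRRS]. The planar case needs a new estimate, Proposition 2.2.

### Local smoothing

Write $U_t=e^{it\sqrt{-\Delta}}$. Fix a real $\chi\in C_c^\infty((1/4,4))$ equal to $1$ on $[1/2,2]$, and let $P_j=\chi(2^{-j}|D|)$. Let $\sigma_E(p,q)$ be the infimum of those $s$ for which

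$$\Big(\sum_{t\in T}\|U_tP_jf\|_q^q\Big)^{1/q}\le C2^{js}\|f\|_p$$

holds for all $j\ge1$ and all $2^{-j}$-separated $T\subset E$. By the Riesz–Thorin theorem, $\sigma_E$ is convex in $(1/p,1/q)$. Define

$$s_E(p,q)=\frac{d+1}2\Big(\frac1p-\frac1q\Big)+\frac{\nu_E(\alpha)}q .$$

The **fractal local smoothing conjecture** [BRRS, Conjecture 1.6] asserts that $\sigma_E=s_E$ whenever $1<p\le q<\infty$ and $q>p'$. See [RS2, Sp] for recent discussions. The following was known.

- One has $\sigma_E\ge s_E$ throughout this range [BRRS, Proposition 4.1].
- Equality holds for $p=2$ [BRRS, Theorem 1.5]. The conjectured estimate holds for radial functions when $p=q$ [BRRS, Theorem 1.1].
- For $\alpha\ge1$, the conjecture follows from Sogge's local smoothing conjecture. That is a theorem of Guth, Wang and Zhang [GWZ] for $d=2$. A proof in higher dimensions has been announced by OpenAI (see [Wa]); we do not use it.
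- Lee, Roncal, Zhang and Zhao [LRZZ] treated sets with $N(E\cap I,\delta)\lesssim(|I|/\delta)^\alpha$ at all scales. In the plane their range is $w>2\alpha/(1+2\alpha)$. They extend it further, with an $\varepsilon$ loss, using sharp local smoothing.

**Theorem B.** *The fractal local smoothing conjecture is false for every $d\ge2$.*

*(i) For every $\beta\in(0,1)$ there is a compact $E\subset[1,2]$ with $\dim_HE=\dim_\theta E=\beta$ for all $\theta$, such that*

$$\sigma_E(p,p)\ge\frac\beta p+\frac{(1-\beta)(d-1)}4\Big(\frac12-\frac1p\Big)\qquad(2\le p\le4).$$

*In particular, $\sigma_E(p,p)>s_E(p,p)$ for $2<p<2+\frac{8\beta}{(d-1)(3+\beta)}$.*

*(ii) Suppose that $0<\alpha<1$ and*

$$0\le w<\frac{2\alpha(1-\alpha)}{d+3+(d-1)\alpha}.$$

*Then $\sigma_E(p,q)>s_E(p,q)$ for some compact $E\subset[1,2]$. Its upper Minkowski dimension can be taken arbitrarily close to $1$.*

On the diagonal, therefore, the conjecture fails for every $2<p<2d/(d-1)$. This is the whole range in which it does not follow from Sogge's conjecture. In the plane we prove a positive result with a threshold of the same shape.

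**Theorem C.** *Let $d=2$, $0<\alpha\le1$ and $w>\frac{2\alpha(1-\alpha)}{2-\alpha}$. Then $\sigma_E(p,q)=s_E(p,q)$ for every $E$.*

Finally, the conjecture cannot be repaired by changing the formula.

**Theorem D.** *Let $d=2$, $0<\alpha<1$ and $0<w<\frac{2\alpha(1-\alpha)}{5+\alpha}$; for example, $(p,q)=(14/5,3)$. There are compact sets $E_0\subset E_1\subset[1,2]$ with the same Assouad spectrum and with $\sigma_{E_0}(p,q)<\sigma_{E_1}(p,q)$.*

### Results used

Besides the quoted results of [BRRS] and standard Fourier analysis, we use two theorems.

1. The planar local smoothing theorem [GWZ], in rescaled form. If $\widehat g$ is supported in $\{\xi\in\mathbb R^2:1/4\le|\xi|\le4\}$ and $R\ge1$, then
$$\int_R^{3R}\|U_sg\|_4^4\,ds\lesssim_\varepsilon R^{1+\varepsilon}\|g\|_4^4.\tag{1.4}$$
2. Rutar's classification [Ru], for Theorem D only. If $\varphi:(0,1)\to[0,1]$ is nondecreasing and $(1-\theta)\varphi(\theta)$ is nonincreasing, then $\varphi$ is the Assouad spectrum of a compact subset of $[0,1]$.

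## 2. The planar estimate: proof of Theorem C

In this section $d=2$, and we work at unit frequency. Let $T\subset\mathbb R$ be a finite set with

$$\#(T\cap I)\le A|I|^\alpha\quad\text{for all intervals }I\text{ with }|I|\ge1.\tag{2.1}$$

Let $\mu$ be the product of Lebesgue measure and counting measure on $\mathbb R^2\times T$.

Let $\tau_0\subset S^1$ be the arc of length $\phi_0=2\pi/100$ centred at $(0,1)$. For an arc $\tau\subset\tau_0$ of length $\phi$, let $\tau^*$ be the concentric arc of length $3\phi/2$, and put

$$\Sigma_\tau=\{\xi:1/4\le|\xi|\le4,\ \xi/|\xi|\in\tau\}.$$

Choose a cutoff $0\le a_\tau\le1$ equal to $1$ on $\Sigma_\tau$. We take it to be the product of a fixed smooth annular cutoff and an angular cutoff supported in $\tau^*$ with $k$th derivative $O(\phi^{-k})$. Let $\mathcal K_\tau(\cdot,t)$ be the convolution kernel of $U_ta_\tau(D)^2$.

The first lemma is an analytic form of the fact that two transversal circular arcs meet at most once.

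**Lemma 2.1.** *Let $\tau_1,\tau_2\subset\tau_0$ have length $\phi$ and distance at least $\phi$. If $|t_1|,|t_2|\ge\phi^{-2}$ and $y_1,y_2\in\mathbb R^2$, then*

$$\int|\mathcal K_{\tau_1}(x-y_1,t_1)\,\mathcal K_{\tau_2}(x-y_2,t_2)|\,dx\lesssim\phi^{-1}|t_1t_2|^{-1/2}.$$

*Proof.* Fix $\tau$ and $|t|\ge\phi^{-2}$. As in [SSS], split $a_\tau^2$ smoothly into sectors of angle about $|t|^{-1/2}$, centred at directions $e\in\tau^*$ that are $\gtrsim|t|^{-1/2}$ apart. Each piece, multiplied by $\exp(it(|\xi|-\xi\cdot e))$, is a bump function adapted to a $1\times|t|^{-1/2}$ rectangle. Integration by parts gives

$$|\mathcal K_\tau(\cdot,t)|\lesssim|t|^{-1/2}\sum_{L=1,2,4,\dots}L^{-10}\sum_e\mathbf 1_{P(e,L)},$$

where $P(e,L)=\{x:|x\cdot e+t|\le L,\ |x\cdot e^\perp|\le L|t|^{1/2}\}$.

Prolong the circular arc $-t\tau^*$ by its two tangent half-lines. The result is the graph of a $C^1$ function $g:\mathbb R\to\mathbb R$. Its derivative is $O(1/|t|)$-Lipschitz and takes values in $\{-e_1/e_2:e\in\tau^*\}\subset[-1,1]$.

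The long axis of $P(e,L)$ is tangent to the graph at the centre $-te$. By Taylor's formula, $P(e,L)\subset\{|x_2-g(x_1)|\le CL^2\}$. The centres are $\gtrsim|t|^{1/2}$ apart, so for fixed $L$ the rectangles have overlap $O(L^2)$. Hence

$$|\mathcal K_\tau(x,t)|\lesssim|t|^{-1/2}\sum_LL^{-8}\,\mathbf 1\{|x_2-g(x_1)|\le CL^2\}.$$

Now let $g_1,g_2$ describe arbitrary translates of the graphs for $(\tau_1,t_1)$ and $(\tau_2,t_2)$. Since $\tau_1^*$ and $\tau_2^*$ are at least $\phi/2$ apart, $g_1'-g_2'$ has constant sign and modulus $\gtrsim\phi$. So the vertical neighbourhoods of widths $CL_1^2$ and $CL_2^2$ meet in area $O(L_1^2L_2^2/\phi)$. Summing in $L_1,L_2$ proves the lemma. ∎

The next proposition is the key estimate. The usual $TT^*$ argument gives the exponent $2+4\alpha$ for a single wave [AHRS, BRRS]. For the minimum of two transversal waves we obtain $2+2\alpha$. The idea is to discard part of the level set before applying $TT^*$, by a double count modelled on Erdős's $n^{3/2}$ bound for unit distances [Er].

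**Proposition 2.2.** *Let $0<\alpha<1$, and let $\tau_1,\tau_2$ be as in Lemma 2.1. Suppose that $\widehat{g_i}$ is supported in $\Sigma_{\tau_i}$ and that $\|g_i\|_2^2\le V$ for $i=1,2$. Then for all $H>0$,*

$$\mu\big\{(x,t):\min_{i=1,2}|U_tg_i(x)|>H\big\}\lesssim_\alpha A\phi^{-\alpha}(V/H^2)^{1+\alpha}.$$

*Proof.* Let $X$ be the set in question, $m=\mu(X)$ and $Y=V/H^2$. Plancherel's theorem gives $m<\infty$, and we may assume $m>0$. By Cauchy–Schwarz, $H\le\sup_t\|U_tg_i\|_\infty\lesssim(\phi V)^{1/2}$, so $Y\gtrsim\phi^{-1}$. Thus, for a suitable absolute constant $C$,

$$r:=CY/\phi\ge\phi^{-2}.$$

For $z=(x,t)\in\mathbb R^2\times T$ define

$$d_i(z)=\int_X|\mathcal K_{\tau_i}(x-y,t-s)|\,\mathbf 1_{|t-s|>r}\,d\mu(y,s).$$

Dyadic summation in (2.1) gives, for every $s$,

$$\sum_{t\in T,\ |t-s|>r}|t-s|^{-1}\lesssim_\alpha Ar^{\alpha-1}.$$

Expand the product $d_1d_2$, integrate in $x$ using Lemma 2.1, and apply Cauchy–Schwarz to the sum in $t$. This gives

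$$\int d_1d_2\,d\mu\lesssim m^2\phi^{-1}Ar^{\alpha-1}.$$

By Chebyshev's inequality, $d_1d_2\lesssim m\phi^{-1}Ar^{\alpha-1}$ on at least half of $X$. Hence there are $i\in\{1,2\}$ and $X'\subset X$ with $\mu(X')\ge m/4$ and

$$\sup_{X'}d_i\lesssim(m\phi^{-1}Ar^{\alpha-1})^{1/2}.\tag{2.2}$$

Define $S:L^2(\mathbb R^2)\to L^2(X',\mu)$ by $Sg(x,t)=U_ta_{\tau_i}(D)g(x)$. The kernel of $SS^*$ is $\mathcal K_{\tau_i}(x-y,t-s)$. Split it according to whether $|t-s|\le r$.

The part with $|t-s|\le r$ is a block matrix indexed by $T$. Each block has norm at most $1$, and each row and column has at most $A(2r)^\alpha$ nonzero blocks. Its norm is therefore at most $A(2r)^\alpha$. The other part has a kernel whose modulus is symmetric, so Schur's test bounds its norm by (2.2).

Since $|Sg_i|>H$ on $X'$, we obtain

$$H^2m/4\le\|Sg_i\|^2\lesssim V\big(Ar^\alpha+(m\phi^{-1}Ar^{\alpha-1})^{1/2}\big).$$

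Therefore $m\lesssim AYr^\alpha+AY^2\phi^{-1}r^{\alpha-1}\lesssim A\phi^{-\alpha}Y^{1+\alpha}$. ∎

From now on $T\subset[R,2R]$, with $R\ge\phi_0^{-2}$. Given $f$, let $f_\tau$ be the Fourier projection of $P_0f$ to $\Sigma_\tau$, and put $u_\tau(x,t)=U_tf_\tau(x)$.

**Lemma 2.3.** *Let $0<\alpha\le1$. If $\tau_0$ is partitioned into arcs $\tau$ of length $\phi\ge R^{-1/2}$, then*

$$\sum_\tau\|u_\tau\|_{L^4(\mu)}^4\lesssim_\varepsilon A\phi^{2-2\alpha}R^{1+\varepsilon}\|f\|_4^4 .$$

*Proof.* Let $e$ be the centre of $\tau$. For $|h|\le\phi^{-2}$, the function $\exp(ih(|\xi|-\xi\cdot e))a_\tau(\xi)$ is a bump adapted to a $1\times\phi$ rectangle. So $U_ha_\tau(D)$ is uniformly bounded on $L^4$, and

$$\|u_\tau(t)\|_4^4\lesssim\phi^2\int_t^{t+\phi^{-2}}\|u_\tau(s)\|_4^4\,ds.$$

For $t\in T$ these intervals lie in $[R,3R]$ and have overlap at most $A\phi^{-2\alpha}$. By (1.4),

$$\|u_\tau\|_{L^4(\mu)}^4\lesssim A\phi^{2-2\alpha}R^{1+\varepsilon}\|f_\tau\|_4^4.$$

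A sector is an intersection of two half-planes, so boundedness of the Hilbert transform gives $\|f_\tau\|_4\lesssim\|a_\tau(D)f\|_4$. Finally, $\sum_\tau\|a_\tau(D)f\|_4^4\lesssim\|f\|_4^4$. This follows by interpolating the bound $L^2\to\ell^2(L^2)$, from bounded overlap, with the bound $L^\infty\to\ell^\infty(L^\infty)$, from the uniform $L^1$ bound on the kernels. ∎

*Proof of Theorem C.* Put

$$\vartheta=\frac\alpha{2-\alpha},\qquad w_0=\frac{2\alpha(1-\alpha)}{2-\alpha},\qquad q_0=2+2\alpha+w_0,\qquad p_0=\frac{q_0}{1+w_0}.$$

Then

$$w_0=\alpha(1-\vartheta)=(2-2\alpha)\vartheta,\qquad\vartheta=q_0\Big(\frac12-\frac1{p_0}\Big).\tag{2.3}$$

We claim that, if $f$ is the indicator function of a set of measure $V$, then

$$\mu\{|U_tP_0f(x)|>H\}\lesssim_\varepsilon AR^{\vartheta+C\varepsilon}H^{-q_0}V^{1+w_0}.\tag{2.4}$$

By splitting the circle into 100 arcs and rotating, it suffices to prove this for $u_{\tau_0}$. For $\alpha=1$ it follows from Lemma 2.3 with $\phi=\phi_0$.

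For $\alpha<1$ we use the broad–narrow decomposition of Bourgain and Guth [BG]. Fix an integer $K\ge2$ with $K^\varepsilon\ge3$. Repeatedly divide $\tau_0$ into $K$ equal parts, so that arcs of generation $l$ have length $\phi_l=\phi_0K^{-l}$. Stop at the last generation $l_*$ with $\phi_{l_*}\ge R^{-1/2}$. Then $3^{l_*}\le R^\varepsilon$.

At a given point, single out the largest child of $\tau$ and its neighbours. This gives

$$|u_\tau|\le3\max_{\tau'}|u_{\tau'}|+K\max_{\tau_1,\tau_2}\min(|u_{\tau_1}|,|u_{\tau_2}|).$$

Here $\tau'$ runs over the children of $\tau$, and $\tau_1,\tau_2$ run over distinct nonadjacent children. Put $H'=H/(K3^{l_*})$. By iteration, $\{|u_{\tau_0}|>H\}$ is covered by the following sets:

- for $1\le l\le l_*$, the set $X_l$ where $\min(|u_{\tau_1}|,|u_{\tau_2}|)>H'$ for some distinct nonadjacent siblings of generation $l$;
- the set $X_*$ where $|u_\tau|>H'$ for some $\tau$ of generation $l_*$.

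Let $X$ be one of these sets, and let $\phi$ be the corresponding arc length. We have the two bounds

$$\mu(X)\lesssim_KA\phi^{-\alpha}(H')^{-2-2\alpha}V^{1+\alpha},\qquad\mu(X)\lesssim A\phi^{2-2\alpha}R^{1+\varepsilon}(H')^{-4}V.\tag{2.5}$$

The second follows from Lemma 2.3. For $X_l$, the first follows from Proposition 2.2, because $\sum_\tau\|f_\tau\|_2^2\lesssim V$ and each arc belongs to at most $K$ pairs.

To prove the first bound for $X_*$, put $Y_\tau=\|f_\tau\|_2^2/(H')^2$. Plancherel's theorem gives $\mu\{|u_\tau|>H'\}\le AR^\alpha Y_\tau$. If this set is nonempty, then $Y_\tau\gtrsim\phi^{-1}$ as before, and so $R\le K^2\phi^{-2}\lesssim_KY_\tau/\phi$. Now sum over $\tau$.

Take the geometric mean of the bounds (2.5), with weights $1-\vartheta$ and $\vartheta$. By (2.3) the powers of $\phi$ cancel. Summing over the $O(\log R)$ sets proves (2.4).

Inequality (2.4) is a restricted weak type $(p_0,q_0)$ bound with constant $A^{1/q_0}R^{1/2-1/p_0+C\varepsilon}$. The dispersive estimate gives an $L^1\to L^\infty(\mu)$ bound $O(R^{-1/2})$. The exponents with the given $\alpha$ and with $w>w_0$ form the open segment between these two points. Since $p\le q$ there, Marcinkiewicz interpolation gives

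$$\Big(\sum_{t\in T}\|U_tP_0f\|_q^q\Big)^{1/q}\lesssim A^{1/q}R^{1/2-1/p+C\varepsilon}\|f\|_p.$$

Finally let $R=2^j$, and let $T$ be the $R$-dilate of a $2^{-j}$-separated subset of $E$. (Bounded values of $j$ are handled by Young's inequality.) By (1.1), condition (2.1) holds with $A\lesssim R^{\nu_E(\alpha)-\alpha+\varepsilon}$. Scaling back costs $R^{2(1/p-1/q)}$. Hence

$$\sigma_E(p,q)\le2\Big(\frac1p-\frac1q\Big)+\frac12-\frac1p+\frac{\nu_E(\alpha)-\alpha}q=s_E(p,q).$$

The reverse inequality is [BRRS, Proposition 4.1]. ∎

## 3. The type set: proof of Theorem A

By (1.1), $s_E$ is a maximum of affine functions of $(1/p,1/q)$, and it extends continuously to $q=\infty$. Put

$$r_E(p,q)=\frac dp-\frac{1-\beta}q-\frac{d-1}2,\qquad S_E=\max(r_E,s_E).$$

Conditions (1.2) and (1.3) say exactly that $S_E\le\frac{d-1}2$. So the region $W$ described in Theorem A is closed and convex. Letting $\theta\to1$ in (1.3) shows that $q\le dp$ on $W$.

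For $\alpha\ge0$ we have $s_E\ge r_E+\alpha/q$, and therefore $S_E=s_E$. Also $\nu_E(\alpha)\le\max(1,\alpha)$. Thus

$$q\Big(S_E-\frac{d-1}2\Big)=w-(d-1)+\nu_E(\alpha)-\alpha\le w-(d-1)+(1-\alpha)_+\qquad(\alpha\ge0).\tag{3.1}$$

### Necessity

We recall the examples from [AHRS, RS1]. Indicator functions below may be replaced by continuous majorants of comparable norm.

Translation invariance forces $p\le q$. If $f$ is the indicator of $B(0,2\delta)$, then $M_Ef\gtrsim\delta^{d-1}$ on a set of measure $\gtrsim\delta N(E,\delta)$. This gives (1.2).

For (1.3), let $I=[t_0,t_0+\ell]\subset[1,2]$ with $\ell=\delta^\theta$, and put $\eta=(\delta/\ell)^{1/2}$. Write $y=(y',y_d)$, and let $f$ be the indicator of

$$\{y:\ ||y|-t_0|\le C\delta,\ |y'|\le3\eta\}.$$

Suppose that $t\in E\cap I$, $|x'|\le\eta\ell$ and $|x_d+t-t_0|\le\delta$. For unit vectors $\omega$ with $|\omega-e_d|\le\eta$ we have $|x'+t\omega'|\le3\eta$ and

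$$|x+t\omega|^2=(x_d+t)^2+|x'|^2+2tx'\cdot\omega'+2tx_d(\omega_d-1)=t_0^2+O(\delta).$$

Hence $M_Ef(x)\gtrsim\eta^{d-1}$. Boundedness of $M_E$ therefore implies

$$\eta^{d-1}\big(N(E\cap I,\delta)\,\delta\,(\eta\ell)^{d-1}\big)^{1/q}\lesssim(\delta\eta^{d-1})^{1/p}.$$

Taking the supremum over $I$ and letting $\delta\to0$ gives (1.3).

### Sufficiency

**Lemma 3.1.** *If $1<p\le2$ and $p\le q<\infty$, then $\sigma_E(p,q)\le S_E(p,q)$.*

*Proof.* For $t\in[1,2]$, the operator $U_tP_j$ has norm $O(1)$ on $L^2$, norm $O(2^{j(d-1)/2})$ on $L^1$, and norm $O(2^{j(d+1)/2})$ from $L^1$ to $L^\infty$. If $q\le p'$, interpolate these bounds and sum over the $O(2^{j(\beta+\varepsilon)})$ times. This gives $\sigma_E\le r_E$.

If $q>p'$, then $(1/p,1/q)$ lies on the segment from $(1,0)$ to $(1/2,1/q_1)$, where $q_1=2q/p'>2$. Along this segment $\alpha$ is constant, so $s_E$ is affine. We have $\sigma_E\le s_E$ at both ends, by the $L^1\to L^\infty$ bound and by [BRRS, Theorem 1.5]. Convexity of $\sigma_E$ finishes the proof. ∎

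The next reduction is standard.

**Lemma 3.2.** *If $1\le p\le q<\infty$ and $\sigma_E(p,q)<\frac{d-1}2$, then $M_E:L^p\to L^q$ is bounded.*

*Proof.* Decompose $f$ into a low-frequency part and Littlewood–Paley pieces $f_j$, $j\ge3$, with frequencies in $[2^{j-1},2^{j+1}]$. The maximal function of the low-frequency part is $\lesssim(1+|\cdot|)^{-d-1}*|f|$, so Young's inequality applies to it.

Let $T$ be a maximal $2^{-j}$-separated subset of $E$. For $|\xi|\ge1$, the Fourier transform of spherical measure is $\sum_\pm e^{\pm i|\xi|}a_\pm(\xi)$, with symbols $a_\pm$ of order $-(d-1)/2$. So for $t\in T$ and $|h|\le1$, both $\mathcal A_{t+2^{-j}h}f_j$ and its $h$-derivative have the form

$$\sum_\pm k_\pm*U_{\pm t}P_jf,\qquad\|k_\pm\|_1\lesssim2^{-j(d-1)/2}.$$

Use $\sup_{|h|\le1}|G(h)|\le|G(0)|+\int_{-1}^1|G'|$, and bound the supremum over $T$ by the $\ell^q(T)$ norm. The minus sign reduces to the plus sign by complex conjugation. We obtain

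$$\|M_Ef_j\|_q\lesssim2^{j(\sigma_E(p,q)-(d-1)/2+\varepsilon)}\|f\|_p,$$

which is summable in $j$ for small $\varepsilon$. ∎

Fix $0<w<d-1$ and consider the ray $q=(1+w)p$. Along it, $\alpha$ increases to infinity with $p$. By (3.1), $S_E<\frac{d-1}2$ for large finite $p$. Let $p_*\ge1$ be the least $p$ on the ray with $S_E\le\frac{d-1}2$. By convexity, $S_E<\frac{d-1}2$ for all $p_*<p<\infty$.

We claim that $\sigma_E\le S_E$ for all $p$ slightly larger than $p_*$. If $p_*<2$, this is Lemma 3.1.

If $d\ge3$, we always have $p_*<2$. Indeed, at $p=2$ we have $\alpha=(d-1)w/2\ge w$, so the right side of (3.1) is at most $\max(w,1)-(d-1)<0$.

It remains to treat $d=2$ and $p_*\ge2$. Let $\alpha_*$ be the value of $\alpha$ at $p_*$; then $\alpha_*\ge w/2>0$. At the point of the ray where $\alpha=w$, the right side of (3.1) vanishes. Hence $\alpha_*\le w<1$, and

$$w\ge\alpha_*>\frac{2\alpha_*(1-\alpha_*)}{2-\alpha_*}.$$

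So Theorem C applies near $p_*$, which proves the claim.

By Lemma 3.2, $M_E$ is bounded at the points of the ray with $p$ slightly larger than $p_*$. Interpolation with the $L^\infty$ bound gives all $p>p_*$. Thus $\mathcal T_E$ contains the interior of $W$. Since $W$ is closed and convex with nonempty interior, $\overline{\mathcal T_E}=W$. ∎

## 4. The counterexample: proof of Theorem B

We construct a wave that is spread out at time $0$ but refocuses at every time in a large subset of $E$. The mechanism is a version of the Talbot effect with many digits. Times and frequencies have small digits in a large base, so they can be multiplied without carries. Restricted-digit constructions of this kind go back to Erdős and Volkmann [EV]. Related ones appear in Dyatlov and Jin's work on the fractal uncertainty principle [DJ].

**Proposition 4.1.** *Let $0<\gamma<1$ and $a\in\{1,\frac12,\frac14,\dots\}$. Put $c=\min(a,\frac12)$ and $\beta=1-a(1-\gamma)$. There is a compact $F\subset[0,\frac12]$ with the following properties.*

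*(i) $\nu_F(\alpha)=\beta$ for $0\le\alpha\le\gamma$. If $a=1$, then $\dim_HF=\dim_\theta F=\gamma$ for all $\theta$.*

*(ii) For almost every $t_0\in[1,\frac32]$, the set $E=t_0+F$ satisfies, for all $1\le p\le4$ and $p\le q<\infty$,*

$$\sigma_E(p,q)\ge\frac{d+1}2\Big(\frac1p-\frac1q\Big)+\frac\beta q+c\Big[\frac{(d-1)(1-\gamma)}2\Big(\frac12-\frac1q\Big)-\frac{d+1}2\Big(\frac1p-\frac1q\Big)\Big].\tag{4.1}$$

*Proof.*

**Step 1: the set.** Let $L_k=2^{k^2}$ and $m_k=L_{k-2}$. Fix $k_0\ge3$ such that $cL_k>L_{k-1}$ for all $k\ge k_0$. For these $k$, the numbers $L_{k-1}$, $cL_k$ and $aL_k$ are multiples of $m_k$.

We define a set $\mathcal S\subset\mathbb N$ of free binary positions. For each $k\ge k_0$:

- divide $(L_{k-1},aL_k]$ into consecutive blocks of length $m_k$, and put the last $\lfloor\gamma m_k\rfloor$ integers of each block into $\mathcal S$;
- put all integers of $(aL_k,L_k]$ into $\mathcal S$.

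Let

$$F=\Big\{\sum_{i\in\mathcal S}\epsilon_i2^{-i}:\epsilon_i\in\{0,1\}\Big\}.$$

Let $Z(j)$ count the integers $i\le j$ in $\bigcup_{k\ge k_0}(aL_k,L_k]$. Then $\limsup_j Z(j)/j=1-a$, and this limit is attained along $j=L_k$. Both $m_k$ and the number $O(2^{4k})$ of blocks up to stage $k$ are $o(L_{k-1})$. Hence, uniformly in $0\le i\le j$,

$$\#(\mathcal S\cap(i,j])=\gamma(j-i)+(1-\gamma)(Z(j)-Z(i))+o(j).\tag{4.2}$$

Also,

$$\sup_{|I|=2^{-i}}N(F\cap I,2^{-j})\asymp2^{\#(\mathcal S\cap(i,j])}.$$

For $0\le\alpha\le\gamma$, (4.2) shows that $\alpha i+\#(\mathcal S\cap(i,j])$ is largest at $i=0$, up to $o(j)$. So $\nu_F(\alpha)=\gamma+(1-\gamma)(1-a)=\beta$.

If $a=1$, then $Z=0$, and (4.2) gives $\dim_\theta F=\gamma$ for all $\theta$. The coin-tossing measure on $F$ gives mass at most $2^{-\gamma j+o(j)}$ to intervals of length $2^{-j}$. So $\dim_HF=\gamma$ as well. This proves (i).

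**Step 2: parameters.** Let $k$ be large. All $o(1)$ terms below refer to $k\to\infty$. Put

$$\lambda=2^{L_k},\quad M=2^{m_k},\quad J=\frac{cL_k}{m_k},\quad Q=M^J=\lambda^c,\quad B=\Big\lfloor\frac{M^{(1-\gamma)/2}}{10J}\Big\rfloor .$$

Since $J\to\infty$ and $\log J=o(\log M)$, both $M$ and $(CJ)^J$ are $Q^{o(1)}$, for any fixed $C$.

Let $F_k\subset F$ consist of the points whose nonzero binary digits lie in positions in $(L_{k-1},L_k]$. This set is $\lambda^{-1}$-separated, and $\#F_k=\lambda^{\beta+o(1)}$. Since $c\le a$, every $t\in F_k$ has the form

$$t=\sum_{l=1}^Jt_lM^{-l}+t',\qquad t_l\in\mathbb Z\cap[0,M^\gamma),\quad0\le t'\le Q^{-1}.\tag{4.3}$$

Write $\mathrm e(y)=e^{2\pi iy}$, and define

$$\Lambda=\Big\{\sum_{l=0}^{J-2}h_lM^l:\ h_l\in\mathbb Z\cap[0,B)\Big\},\qquad G(y,t)=\sum_{h\in\Lambda}\mathrm e\Big(hy+\frac{th^2}Q\Big).$$

Then $\Lambda\subset[0,Q/M)$ and $\#\Lambda=B^{J-1}=Q^{(1-\gamma)/2+o(1)}$.

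**Step 3: concentration at times in $F_k$.** We claim that there is a set $\Omega\subset[0,1)$ such that

$$|\Omega|\ge\frac{Q^{-o(1)}}{\#\Lambda},\qquad|G(y,t)|\ge\tfrac12\#\Lambda\quad\text{for all }y\in\Omega,\ t\in F_k.\tag{4.4}$$

Let $t\in F_k$ and $h\in\Lambda$. Multiplying out (4.3) gives

$$(t-t')h^2/Q=\sum_{i\in\mathbb Z}c_iM^i,$$

with integers $0\le c_i\le J^2M^\gamma B^2\le M/100$. The terms with $i\ge0$ are integers. The terms with $i<0$ sum to at most $1/50$. Moreover, $0\le t'h^2/Q\le M^{-2}$. Thus

$$th^2/Q\in\mathbb Z+[0,\tfrac1{40}].$$

Let $\Omega$ consist of the $y\in[0,1)$ whose first $J-1$ digits in base $M$ are less than $\lfloor M/(40JB)\rfloor$. Then $|\Omega|\ge(80JB)^{-(J-1)}$.

For $y\in\Omega$ and $0\le l\le J-2$, the fractional part of $M^ly$ is at most $1/(40JB)$. Hence $hy\in\mathbb Z+[0,\frac1{40}]$ for all $h\in\Lambda$. Every term of $G(y,t)$ therefore has real part at least $\cos(\pi/10)>\frac12$. This proves (4.4).

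**Step 4: no concentration at a typical time.** We claim that, for almost every $t_0\in[1,\frac32]$,

$$\|G(\cdot,-t_0)\|_{L^4[0,1]}\le Q^{o(1)}(\#\Lambda)^{1/2}.\tag{4.5}$$

Majorize $\mathbf 1_{[1,3/2]}$ by a nonnegative Schwartz function whose Fourier transform, taken with the character $\mathrm e$, is supported in $[-1,1]$. Expanding the fourth power gives

$$\int_1^{3/2}\|G(\cdot,-t)\|_4^4\,dt\lesssim\#\big\{(n_1,\dots,n_4)\in\Lambda^4:\ n_1+n_2=n_3+n_4,\ |n_1^2+n_2^2-n_3^2-n_4^2|\le Q\big\}.$$

Such a quadruple is determined by $n_1$, $u=n_3-n_1$ and $v=n_4-n_1$. The last condition reads $2|uv|\le Q$.

Elements of $\Lambda-\Lambda$ have base $M$ expansions with digits in $(-B,B)$. If the highest nonzero digit is in position $l$, then the element has modulus at least $M^l/2$, because $B\le M/4$. There are at most $(2B)^{l+1}$ such elements.

If $u,v\ne0$ have highest positions $l,l'$, then $M^{l+l'}\le4|uv|\le2M^J$, and so $l+l'\le J$. Including the case $uv=0$, the number of pairs $(u,v)$ is therefore at most

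$$2(2B)^{J-1}+J^2(2B)^{J+2}=Q^{o(1)}\#\Lambda .$$

So the integral is at most $Q^{o(1)}(\#\Lambda)^2$. By Chebyshev's inequality, the integrand exceeds $k^2$ times this bound only on a set of measure at most $k^{-2}$. Since $k^2=Q^{o(1)}$, the Borel–Cantelli lemma gives (4.5).

**Step 5: the wave.** Fix $t_0$ satisfying (4.5). Put $n=d-1$ and $\kappa=(4\pi\lambda/Q)^{1/2}$. Let

$$\psi(z)=\int e^{iz\cdot\zeta}\rho(\zeta)\,d\zeta,$$

where $\rho$ is a smooth probability density on $\mathbb R^d$. We take its support so close to $0$ that $|\psi|\ge\frac12$ on $[0,2\pi]^n\times[-1,1]$. Define

$$f(x)=e^{i\lambda x_d}\,\psi\Big(\kappa x',\frac{\lambda x_d}Q\Big)\prod_{i=1}^nG\Big(\frac{\kappa x_i}{2\pi},-t_0\Big).$$

Put $\upsilon=\kappa^{-n}Q/\lambda\asymp(Q/\lambda)^{(d+1)/2}$. The periodicity of $G$, the decay of $\psi$ and (4.5) give

$$\|f\|_p\le Q^{o(1)}\upsilon^{1/p}(\#\Lambda)^{n/2}\qquad(1\le p\le4).\tag{4.6}$$

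We can also write

$$f(x)=\sum_{\mathbf h\in\Lambda^n}\mathrm e\Big(-\frac{t_0|\mathbf h|^2}Q\Big)\int e^{ix\cdot\xi}\rho(\zeta)\,d\zeta,\qquad\xi=\Big(\kappa(\mathbf h+\zeta'),\ \lambda+\frac{\lambda\zeta_d}Q\Big).$$

Here $|\mathbf h|\lesssim Q/M$ and $|\xi'|\lesssim(\lambda Q)^{1/2}/M$. In particular $|\xi|=\lambda(1+o(1))$, so $P_{L_k}f=f$. Since $Q^2\le\lambda$, we have $|\xi'|^4/\lambda^3\lesssim M^{-4}$. Therefore

$$|\xi|=\xi_d+\frac{|\xi'|^2}{2\xi_d}+O(M^{-4})=\xi_d+\frac{2\pi|\mathbf h|^2}Q+O(M^{-1}).$$

It follows that, for $t\in F_k$ and $z=x_d+t_0+t$,

$$U_{t_0+t}f(x)=e^{i\lambda z}\psi\Big(\kappa x',\frac{\lambda z}Q\Big)\prod_{i=1}^nG\Big(\frac{\kappa x_i}{2\pi},t\Big)+O\big(M^{-1}(\#\Lambda)^n\big).$$

By (4.4), this has modulus $\gtrsim(\#\Lambda)^n$ whenever $\kappa x'/2\pi\in\Omega^n$ and $|z|\le Q/\lambda$. That set has measure $\gtrsim\upsilon|\Omega|^n$. Together with (4.6), this gives

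$$\frac{\big(\sum_{t\in F_k}\|U_{t_0+t}f\|_q^q\big)^{1/q}}{\|f\|_p}\ge\lambda^{\beta/q-o(1)}\,\upsilon^{1/q-1/p}\,(\#\Lambda)^{n(1/2-1/q)}.$$

Substituting $\upsilon\asymp\lambda^{-(1-c)(d+1)/2}$ and $\#\Lambda=\lambda^{c(1-\gamma)/2+o(1)}$ proves (4.1). ∎

*Proof of Theorem B.* For (i), take $a=1$, $\gamma=\beta$ and $p=q$. Then (4.1) is the stated lower bound. With $\alpha=(d-1)(p-2)/2$, we have

$$p\,\sigma_E(p,p)\ge\beta+\tfrac14(1-\beta)\alpha,\qquad p\,s_E(p,p)=\max(\alpha,\beta).$$

The first quantity is larger when $0<\alpha<4\beta/(3+\beta)$, which is the stated range of $p$.

For (ii), note that $p=q/(1+w)\le2+2\alpha/(d-1)<4$. Take $\gamma=\alpha$ and any $a$. Since $\nu_E(\alpha)=\beta$ and $q-2=w+2\alpha/(d-1)$, inequality (4.1) becomes

$$\sigma_E(p,q)\ge s_E(p,q)+\frac c{4q}\Big[2\alpha(1-\alpha)-\big(d+3+(d-1)\alpha\big)w\Big].$$

The bracket is positive by hypothesis. Finally, $\dim_0E=1-a(1-\alpha)$ tends to $1$ as $a\to0$. ∎

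## 5. Equal spectra, different exponents: proof of Theorem D

Fix $(p,q)$ as in the theorem. Since $w>0$, there is $\beta_0\in(\alpha,1)$ such that

$$\frac{2(1-\gamma)}{2-\gamma}<\frac w\alpha\qquad\text{for all }\gamma\in[\beta_0,1].\tag{5.1}$$

**Lemma 5.1.** *Suppose that $H\subset[1,2]$ has $b_H(\theta)=\min(B,\gamma(1-\theta))$, where $\beta_0\le\gamma\le1$ and $0<B\le\gamma$. Then $\sigma_H(p,q)\le s_H(p,q)$.*

*Proof.* By (1.1),

$$\nu_H(\alpha')=B+(1-B/\gamma)\alpha'\qquad(0\le\alpha'\le\gamma).\tag{5.2}$$

So $s_H$ is affine in $(1/p,1/q)$ on the region $0\le\alpha'\le\gamma$.

Consider the segment whose endpoints have $(\alpha,w)$-coordinates $(0,0)$ and $(\gamma,\gamma w/\alpha)$. It contains our point. At the first endpoint both exponents equal $2$, and $\sigma_H\le B/2=s_H$ by Plancherel's theorem. At the second endpoint, $\sigma_H=s_H$ by (5.1) and Theorem C. Convexity of $\sigma_H$ proves the lemma. ∎

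By Theorem B(ii), choose a compact $E$ with $\dim_0E\ge\beta_0$ and $\sigma_E(p,q)>s_E(p,q)$. Choose an integer $m$ such that

$$s_E(p,q)+\frac1{mq}<\sigma_E(p,q).$$

Let $\theta_i=i/m$. For $1\le i\le m$ put

$$B_i=b_E(\theta_{i-1}),\qquad\gamma_i=\min\Big(1,\frac{B_i}{1-\theta_i}\Big),$$

with $\gamma_m=1$. Then $0<B_i\le\gamma_i$ and $\gamma_i\ge\dim_{\theta_{i-1}}E\ge\beta_0$. By Rutar's theorem and a translation, there are compact sets $H_i\subset[1,2]$ with

$$b_{H_i}(\theta)=\min(B_i,\gamma_i(1-\theta)).$$

Put $E_0=H_1\cup\dots\cup H_m$ and $E_1=E_0\cup E$. For a finite union, both $b$ and $\sigma$ equal the maximum of their values on the pieces.

For $\theta\in[\theta_{i-1},\theta_i]$ we have

$$b_E(\theta)\le\min(B_i,1-\theta)\le b_{H_i}(\theta).$$

The second inequality is clear if $\gamma_i=1$. Otherwise it follows from $\gamma_i(1-\theta)\ge\gamma_i(1-\theta_i)=B_i$. Thus $b_E\le b_{E_0}$, and so $E_0$ and $E_1$ have the same Assouad spectrum.

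On the other hand, $1-B_i/\gamma_i\le\theta_i$. By (5.2) and (1.1),

$$\nu_{H_i}(\alpha)\le b_E(\theta_{i-1})+\alpha\theta_i\le\nu_E(\alpha)+\frac1m .$$

Lemma 5.1 now gives

$$\sigma_{E_0}(p,q)\le\max_is_{H_i}(p,q)\le s_E(p,q)+\frac1{mq}<\sigma_E(p,q)\le\sigma_{E_1}(p,q).\qquad∎$$

## 6. What remains open

Theorem A does not decide boundedness on the boundary of the type set.

In the plane, Theorems B and C leave the conjectured smoothing exponent undecided for $0<\alpha<1$ and

$$\frac{2\alpha(1-\alpha)}{5+\alpha}\le w\le\frac{2\alpha(1-\alpha)}{2-\alpha}.$$

We do not claim that either threshold is optimal. We also do not know whether Theorem D holds for $p=q$.

The sets in Theorem B(i) have quasi-Assouad dimension $\beta$. Their Assouad dimension is $1$, because $\mathcal S$ contains arbitrarily long runs of consecutive integers. They therefore do not contradict the conjecture in [LRZZ], which assumes a uniform Assouad bound. That conjecture remains open, even for the middle-third Cantor set.

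## References

[AHRS] T. Anderson, K. Hughes, J. Roos, A. Seeger, *$L^p\to L^q$ bounds for spherical maximal operators*, Math. Z. 297 (2021), 1057–1074.

[BG] J. Bourgain, L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011).

[BRRS] D. Beltran, J. Roos, A. Rutar, A. Seeger, *A fractal local smoothing problem for the wave equation*, Bull. Lond. Math. Soc. 57 (2025), 3667–3690. Numbering as in arXiv:2501.12805.

[BRS] D. Beltran, J. Roos, A. Seeger, *Spherical maximal operators with fractal sets of dilations on radial functions*, arXiv:2412.09390.

[DJ] S. Dyatlov, L. Jin, *Resonances for open quantum maps and a fractal uncertainty principle*, Comm. Math. Phys. 354 (2017).

[Er] P. Erdős, *On sets of distances of $n$ points*, Amer. Math. Monthly 53 (1946).

[EV] P. Erdős, B. Volkmann, *Additive Gruppen mit vorgegebener Hausdorffscher Dimension*, J. Reine Angew. Math. 221 (1966).

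[FY] J. M. Fraser, H. Yu, *New dimension spectra: finer information on scaling and homogeneity*, Adv. Math. 329 (2018), 273–328.

[GWZ] L. Guth, H. Wang, R. Zhang, *A sharp square function estimate for the cone in $\mathbb R^3$*, Ann. of Math. 192 (2020), 551–581.

[LRZZ] S. Lee, L. Roncal, F. Zhang, S. Zhao, *Endpoint estimates for the fractal circular maximal function and related local smoothing*, arXiv:2506.20390.

[RS1] J. Roos, A. Seeger, *Spherical maximal functions and fractal dimensions of dilation sets*, Amer. J. Math. 145 (2023), 1077–1110.

[RS2] J. Roos, A. Seeger, *Problems on spherical maximal functions*, arXiv:2511.11283.

[Ru] A. Rutar, *Attainable forms of Assouad spectra*, Indiana Univ. Math. J. 73 (2024).

[Sc] W. Schlag, *A generalization of Bourgain's circular maximal theorem*, J. Amer. Math. Soc. 10 (1997).

[Sp] R. Schippa, *Weighted decoupling inequalities via fractal bilinear Kakeya estimates*, arXiv:2610.32655.

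[SS] W. Schlag, C. D. Sogge, *Local smoothing estimates related to the circular maximal theorem*, Math. Res. Lett. 4 (1997).

[SSS] A. Seeger, C. D. Sogge, E. M. Stein, *Regularity properties of Fourier integral operators*, Ann. of Math. 134 (1991).

[SWW] A. Seeger, S. Wainger, J. Wright, *Pointwise convergence of spherical means*, Math. Proc. Cambridge Philos. Soc. 118 (1995).

[Wa] X. Wang, *OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective*, arXiv:2611.30274.
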